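\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Tt}{\mathbf{T}}
\newcommand{\Nn}{\mathbf{N}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Collision arcs and Arnold diffusion in the elliptic Hill problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The elliptic Hill problem describes the relative motion of two small bodies which travel near the same Keplerian ellipse. When the ellipse is a circle, the Jacobi integral keeps the speed of their close encounters bounded. We prove that this bound fails for every eccentricity $e\in(0,1)$. Above a threshold, the energy of the encounters can follow any prescribed function of time whose logarithmic derivative is at most a small multiple of $e$. In particular, there are collision-free solutions whose energy grows exponentially, and others whose energy oscillates between a fixed level and infinity. The same proof gives Arnold diffusion in the planar elliptic restricted three-body problem, for every eccentricity and all small mass ratios, at a rate independent of the mass ratio.
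\end{abstract}

\maketitle

\section{Introduction}

Let $R:\R\to\R^2$ be a counterclockwise solution of the Kepler equation $\ddot R=-R/|R|^3$, with semi-major axis $1$ and eccentricity $e\in[0,1)$. We regard $R$ as the position of a planet of mass $m$ relative to a sun of mass $1-m$. In the \emph{planar elliptic restricted three-body problem}, the position $x$ of a massless body relative to the planet satisfies
\begin{equation}\label{eq:R3}
\ddot x=-m\,\frac{x}{|x|^3}-(1-m)\left(\frac{R+x}{|R+x|^3}-\frac{R}{|R|^3}\right).
\end{equation}
Setting $x=m^{1/3}q$ and letting $m$ tend to $0$, one obtains the \emph{elliptic Hill problem} \cite{Ich}, written here in non-rotating axes:
\begin{equation}\label{eq:Hill}
\ddot q+A(t)\,q=-\frac{q}{|q|^3},\qquad A(t):=\mathcal A(R(t)),\qquad \mathcal A(x):=\frac{1}{|x|^3}\left(\mathrm{Id}-3\,\frac{x\otimes x}{|x|^2}\right).
\end{equation}
This is the basic model for the gravitational interaction of two small bodies on neighboring orbits, and $e$ is its only parameter. When $e=0$ it is Hill's lunar problem, and the Jacobi function
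\[
\cJ:=\frac12|\dot q|^2-\frac1{|q|}+\frac12\,q\cdot Aq-q\wedge\dot q
\]
is a first integral.

\medskip

Arnold \cite{Arn} conjectured that the instability he had discovered in nearly integrable systems is present in the three-body problem. For \eqref{eq:R3} and \eqref{eq:Hill}, one asks whether a positive eccentricity allows quantities which are conserved, or nearly conserved, in the circular case to drift by a large amount.

\medskip

For \eqref{eq:R3} there are several positive answers. Far from the primaries and for small $e$, a large drift of the angular momentum was obtained by Delshams, Kaloshin, de la Rosa and Seara \cite{DKRS} for very small $m$, and by Guardia, Paradela and Seara \cite{GPS} for all $m<1/2$. Horseshoes have recently been found in the same region for all masses and eccentricities \cite{Horse}. Drift along mean motion resonances is proved in \cite{FGKR,GKMR} for small $e$, under hypotheses which are checked numerically. These orbits stay away from the planet and are lost in the limit \eqref{eq:Hill}.

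Closer to the planet, one can use the Lyapunov orbits about a Lagrange point. This was done with numerical verification in \cite{CGL}, and in \cite{BGS} for a four-body version of \eqref{eq:Hill}. A computer assisted proof of Capi\'nski and Gidea gives the following.

\begin{theorem}[\cite{CG}]\label{th:CG}
Let $m=2.089\cdot10^{-4}$ and $0<e\le1.6\cdot10^{-5}$. Then \eqref{eq:R3} has solutions along which the Hamiltonian of the circular problem increases by $10^{-6}$ in a time less than $1/(4e)$.
\end{theorem}

In the drift results just quoted the eccentricity is small and, once it is fixed, the drift takes place in a bounded range. To our knowledge, it was not known, for any value of $e$, whether repeated encounters in the elliptic Hill problem can produce arbitrarily large speeds. We shall show that they can, for every $e\in(0,1)$, and that the growth can be prescribed.

\medskip

We measure the size of a solution of \eqref{eq:Hill} by its \emph{energy}
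\[
\cE:=\frac12|\dot q|^2-\frac1{|q|}+|q|^2 .
\]
The energy can also grow for a trivial reason, namely because the two bodies drift apart along the ellipse and never meet again. To exclude this, we keep track of the encounters.

\begin{definition}\label{de:enc}
A curve $q$ has an \emph{encounter of speed $v>0$} at time $t$ if, at this time,
\[
0<|q|\le1,\qquad q\cdot\dot q=0\qquad\text{and}\qquad\frac12|\dot q|^2-\frac1{|q|}=\frac{v^2}2 .
\]
A solution $x$ of \eqref{eq:R3} has an encounter of speed $V$ if $m^{-1/3}x$ has an encounter of speed $m^{-1/3}V$.
\end{definition}

At an encounter we have $\cJ=v^2/2+\cO(1+v)$. Hence, when $e=0$, the speeds of the encounters of a given solution are bounded. Our main result shows that the situation is entirely different when $e>0$.

\begin{theorem}\label{th:main}
For every $e_*\in(0,1)$ there exist $C_0,C\ge1$ with the following property. Let $0<e\le e_*$ and let $F:\R\to\R$ be a $\mathcal C^1$ function such that
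\[
F\ge\frac{C_0}{e}\qquad\text{and}\qquad|F'|\le\frac{e}{C_0}\,F .
\]
Then \eqref{eq:Hill} has a collision-free solution, defined on $\R$, which has encounters of speeds $v_n$ at times $t_n$, $n\in\Z$, with
\begin{equation}\label{eq:concl1}
1\le t_{n+1}-t_n\le C,\qquad\left|\log\frac{v_n^2}{2F(t_n)}\right|\le C\,e,\qquad|q(t_n)|\le\frac{C}{F(t_n)} .
\end{equation}
Moreover, at all times,
\begin{equation}\label{eq:concl2}
\frac FC\le\cE\le C\,F,\qquad\frac1{C\,F}\le|q|\le C\sqrt F,
\end{equation}
and $|\cJ-F|\le C\,e\,F$.
\end{theorem}

Suitable choices of $F$ give the following behaviors.

\begin{corollary}\label{co:final}
For every $e\in(0,1)$, the elliptic Hill problem has collision-free solutions, with encounters separated by bounded intervals of time, of each of the following types as $t$ tends to $+\infty$:
\begin{itemize}
\item[(i)] $\cE$ is comparable to $\exp(\lambda t)$, for any given $\lambda\in(0,e/C_0]$;
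\item[(ii)] $\cE$ is comparable to $t^\alpha$, for any given $\alpha\ge0$;
\item[(iii)] $\limsup\cE=+\infty$ and $\liminf\cE<+\infty$.
\end{itemize}
In each case $v_n^2$ is comparable to $\cE(t_n)$, and the type as $t$ tends to $-\infty$ can be chosen independently.
\end{corollary}

No solution grows faster than exponentially, and the order $e$ of the rate in (i) cannot be improved (see Remark~\ref{re:sharp}). The construction leaves a free binary choice at each encounter, which produces chaotic motions at every large scale of energy.

\begin{theorem}\label{th:entropy}
For $0<e\le e_*$ and every constant $F\ge C_0/e$, the time $2\pi$ map of \eqref{eq:Hill} has a compact invariant set on which \eqref{eq:concl2} holds and on which its topological entropy is at least $1/C$.
\end{theorem}

Our estimates are uniform in the mass ratio, so they also apply to the restricted problem itself.

\begin{theorem}\label{th:restricted}
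Let $0<e\le e_*$ and $0<m<1$, and let $F:\R\to\R$ be a $\mathcal C^1$ function such that
\[
\frac{C_0\,m^{2/3}}{e}\le F\le\frac{e^2}{C_0}\qquad\text{and}\qquad|F'|\le\frac e{C_0}\,F .
\]
Then \eqref{eq:R3} has a collision-free solution, defined on $\R$ and satisfying $m/(CF)\le|x|\le C\sqrt F$, which has encounters of speeds $V_n$ at times $t_n$, $n\in\Z$, with
\[
1\le t_{n+1}-t_n\le C\qquad\text{and}\qquad\left|\log\frac{V_n^2}{2F(t_n)}\right|\le C\,e .
\]
\end{theorem}

In the circular problem, $3-V_n^2$ is the Jacobi constant, up to an error which tends to $0$ with $m$. Theorem~\ref{th:restricted} therefore gives Arnold diffusion for every $e\in(0,1)$ and all small $m$. For fixed $e$, the speed of the encounters passes from the order $m^{1/3}$ to a value independent of $m$ in a time of order $|\log m|$.

\medskip

The solutions we construct are of Poincar\'e's \emph{second species} \cite{Poi}: they shadow chains of arcs which start and end at a collision. H\'enon \cite{Hen} described such arcs for the circular Hill problem at large energy. Bolotin and MacKay \cite{BM} proved a shadowing theorem which applies to the circular restricted problem. The work closest to ours is that of Bolotin \cite{Bol1,Bol2}, who extended this theory to time dependent systems and described the shadowing orbits by a skew product of symplectic maps. He obtained a drift of the Jacobi constant in \eqref{eq:R3} when $e$ is small, $m$ is small in terms of $e$, and the speed of the encounters is of order one.

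We follow this general scheme. We prove the shadowing statement from scratch, since we need it uniformly over an unbounded range of speeds. The idea of producing a drift by switching between several maps goes back at least to \cite{Moe,GT}. The propagation of nearly constant curves in Section 5 is a simple instance of the use of discs and cone conditions in \cite{CG}.

\medskip

What allows us to treat all eccentricities is an exact description of the collision arcs of \eqref{eq:Hill}. They are Jacobi fields along the ellipse which vanish at two conjugate points. The location of these points is known in astrodynamics \cite{Ste}. We show that, in terms of the polar angle seen from the \emph{empty} focus, the arcs can be computed completely. An infinite family of them is non-degenerate for every starting point and every $e$. Long arcs move the position of the encounter around the ellipse at almost no cost. A short arc gains energy if it starts at the perihelion, and loses energy if it starts at the aphelion.

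\begin{remark}
The constants $C_0$ and $C$ are not computed, and we make no claim about the measure of the set of solutions we construct. Our method relies on close encounters and says nothing about orbits which avoid them.
\end{remark}

Section 2 describes the collision arcs. In Section 3 we build chains of arcs which gain or lose energy. Section 4 contains the analysis of a single encounter, and in Section 5 we connect consecutive encounters. The theorems are proved in Section 6.

\medskip

From now on $e_*$ is fixed and $e\in[0,e_*]$. The letters $c$ and $C$ denote positive constants which depend only on $e_*$ and may change from line to line. The same holds for the constants in $\cO(\cdot)$. None of them depends on $C_0$, which is chosen last. The objects attached to the ellipse are periodic in time and smooth in $e\in[0,e_*]$, so bounds for them are uniform by compactness.

\section{Collision arcs}

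A \emph{Jacobi field} is a solution of the linearized Kepler equation
\[
\ddot Y+A(t)\,Y=0 .
\]
Since $A$ is symmetric, $\dot Y\cdot Z-Y\cdot\dot Z$ is constant for any two Jacobi fields $Y$ and $Z$. A \emph{collision arc} is the restriction of a nonzero Jacobi field to the interval between two consecutive zeros.

\medskip

Let $b:=\sqrt{1-e^2}$. In terms of the eccentric anomaly $E$, we may assume that
\[
R=(\cos E-e,\,b\sin E),\qquad t=E-e\sin E .
\]
The empty focus is $P:=(-2e,0)$. We set
\[
r:=|R|=1-e\cos E,\qquad\bar r:=|R-P|=1+e\cos E,
\]
and we denote by $\psi$ the polar angle of $R-P$, with $\psi(0)=0$. A direct computation gives
\begin{equation}\label{eq:psi}
\dot\psi=\frac{b}{r\bar r},\qquad|\dot R|^2=\frac{\bar r}{r},\qquad\psi(t+2\pi)=\psi(t)+2\pi .
\end{equation}
We use either $t$ or $\psi$ as the independent variable. The perihelion is at $\psi=0$ and the aphelion is at $\psi=\pi$.

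Let $\Tt:=\dot R/|\dot R|$ and let $\Nn$ be the outward unit normal to the ellipse. From $R\wedge\dot R=b$ and the reflection property of the ellipse, we get
\begin{equation}\label{eq:optic}
\frac Rr\cdot\Nn=\frac b{\sqrt{r\bar r}}\qquad\text{and}\qquad\frac Rr+\frac{R-P}{\bar r}=\frac{2b}{\sqrt{r\bar r}}\,\Nn .
\end{equation}

\begin{lemma}\label{le:jacobi}
The vector field $Y=s\,\dot R+\frac{\sqrt{r\bar r}}{2b}\,w\,\Nn$ is a Jacobi field if and only if there is a constant $a$ such that
\begin{equation}\label{eq:sw}
\partial_\psi^2w+w=2a\qquad\text{and}\qquad b\,\partial_\psi s=\frac{a\,r^2}2-w .
\end{equation}
In this case, at any zero of $Y$,
\begin{equation}\label{eq:vel}
2\sqrt{r\bar r}\;\dot Y=a\,r\,\Tt+\partial_\psi w\,\Nn .
\end{equation}
\end{lemma}

\begin{proof}
A Jacobi field $Y$ is the derivative at $\lambda=0$ of a family $R_\lambda$ of solutions of the Kepler equation. Their semi-major axes $a_\lambda$ and empty foci $P_\lambda$ depend smoothly on $\lambda$, and
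\[
|R_\lambda|+|R_\lambda-P_\lambda|=2a_\lambda .
\]
Let $a$ and $P'$ be the derivatives of $a_\lambda$ and $P_\lambda$ at $\lambda=0$. Differentiating and using \eqref{eq:optic}, we find
\[
w=2a+P'\cdot(\cos\psi,\sin\psi),
\]
which gives the first equation.

The Kepler energy of $R_\lambda$ is $-1/(2a_\lambda)$. Differentiating, and using $\dot R\cdot\dot\Nn=-\ddot R\cdot\Nn$ together with \eqref{eq:optic}, we find
\[
\frac a2=\dot R\cdot\dot Y-\ddot R\cdot Y=|\dot R|^2\,\dot s-\frac{\sqrt{r\bar r}}{b}\,w\,\ddot R\cdot\Nn=\frac{\bar r}{r}\,\dot s+\frac w{r^2}.
\]
By \eqref{eq:psi}, this is the second equation. The converse holds because the Jacobi fields and the solutions $(s,w,a)$ of \eqref{eq:sw} both form spaces of dimension $4$.

At a zero of $Y$ we have $\dot Y=\dot s\,\dot R+\frac{\sqrt{r\bar r}}{2b}\,\dot w\,\Nn$, and \eqref{eq:vel} follows from \eqref{eq:psi} and \eqref{eq:sw}.
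\end{proof}

We define the $2\pi$-periodic function
\[
h(\psi):=1-\frac{r^2}4,\qquad\text{which satisfies}\qquad c\le h\le1-c .
\]
Given an integer $k\ge1$ and $\psi\in\R$, there is a unique $\theta=\theta_k(\psi)\in(0,\pi/2)$ such that
\begin{equation}\label{eq:theta}
2\tan\theta=\int_\psi^{\psi+2k\pi+2\theta}h .
\end{equation}
Indeed, the difference between the two sides is negative at $\theta=0$, tends to $+\infty$ at $\pi/2$, and has derivative $2/\cos^2\theta-2h>0$. The function $\theta_k$ is smooth in $(\psi,e)$ and $2\pi$-periodic in $\psi$. We set
\[
\varphi_k(\psi):=\psi+2k\pi+2\theta_k(\psi).
\]
Differentiation of \eqref{eq:theta} gives $\varphi_k'-1=\cos^2\theta_k\,\big(h(\varphi_k)\,\varphi_k'-h\big)$, that is,
\begin{equation}\label{eq:phiprime}
\varphi_k'(\psi)=\frac{1-h(\psi)\cos^2\theta_k(\psi)}{1-h(\varphi_k(\psi))\cos^2\theta_k(\psi)} .
\end{equation}
When $e=0$, equation \eqref{eq:theta} is the classical equation $\tan(\Delta/2)=3\Delta/8$ for the duration $\Delta$ of H\'enon's arcs.

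\begin{proposition}\label{pr:arc}
Let $k\ge1$, $\psi_0\in\R$, $\theta:=\theta_k(\psi_0)$ and $\psi_1:=\varphi_k(\psi_0)$. Denote by $t_0$ and $t_1$ the times corresponding to $\psi_0$ and $\psi_1$. Then:
\begin{itemize}
\item[(i)] The Jacobi fields which vanish at $t_0$ and $t_1$ are the multiples of a single field $Y$, which has no zero in $(t_0,t_1)$.
\item[(ii)] The field $Y$ can be normalized so that
\[
2\sqrt{r\bar r}\;\dot Y=-\frac r2\cos\theta\;\Tt\pm\sin\theta\;\Nn,
\]
with the sign $+$ at $t_0$ and the sign $-$ at $t_1$.
\item[(iii)] The value of $r\bar r\,|\dot Y|^2$ at $t_1$ is equal to its value at $t_0$ divided by $\varphi_k'(\psi_0)$.
\end{itemize}
\end{proposition}

\begin{proof}
We use Lemma~\ref{le:jacobi}. The function $w$ is a trigonometric polynomial of degree at most one which vanishes at $\psi_0$ and $\psi_0+2\theta$. Since these points are distinct modulo $2\pi$, the pair $(w,a)$ is a multiple of
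\[
w=\cos(\psi-\psi_0-\theta)-\cos\theta,\qquad a=-\frac12\cos\theta ,
\]
and $s$ is then determined by $s(\psi_0)=0$. For this choice of $(w,a)$,
\[
b\,\partial_\psi s=h\cos\theta-\cos(\psi-\psi_0-\theta).
\]
Hence $b\,s(\psi_1)=\cos\theta\int_{\psi_0}^{\psi_1}h-2\sin\theta$, which vanishes by \eqref{eq:theta}.

The zeros of $w$ in $(\psi_0,\psi_1)$ are the points $\psi_0+2j\pi$ and $\psi_1-2j\pi$, for $j=1,\dots,k$. At these points
\[
b\,s=\pm j\cos\theta\int_0^{2\pi}h\neq0 .
\]
This proves (i).

Statement (ii) follows from \eqref{eq:vel}. It implies that, at both ends,
\[
4\,r\bar r\,|\dot Y|^2=\frac{r^2}4\cos^2\theta+\sin^2\theta=1-h\cos^2\theta ,
\]
and (iii) follows from \eqref{eq:phiprime}.
\end{proof}

For $\sigma\in\{0,1\}$, we call $(-1)^\sigma Y$ the \emph{collision arc of type $(k,\sigma)$} starting at $t_0$. Its duration is larger than $2\pi$.

By (ii), the two components of the initial velocity of an arc have opposite signs, while those of its final velocity have the same sign. Thus the final velocity of one arc is never parallel to the initial velocity of the next one. This will allow us to join them by a collision-free Kepler hyperbola.

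\section{Chains which gain or lose energy}

To a word $\kk=(k_1,\dots,k_j)$ of positive integers we associate
\[
\varphi_\kk:=\varphi_{k_j}\circ\dots\circ\varphi_{k_1}\qquad\text{and}\qquad G_\kk:=-\log\varphi_\kk' .
\]
Consider a chain of consecutive collision arcs with indices $k_1,\dots,k_j$ which starts at $\psi$, the arcs being rescaled so that the speed is continuous at the junctions. By Proposition~\ref{pr:arc} (iii), the logarithm of $r\bar r\,|\dot Y|^2$ increases by $G_\kk(\psi)$ from one end of the chain to the other. We show that this quantity can be given either sign, wherever the chain starts.

\begin{proposition}\label{pr:words}
There exist integers $K,L\ge1$ and constants $0<c_1\le C_1$, depending only on $e_*$, with the following properties. Every word $\kk$ of length at most $L$ in the letters $1$ and $K$ satisfies $|G_\kk|\le C_1e$. For every $\psi\in\R$ there are two such words $\kk^+$ and $\kk^-$ for which
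\[
G_{\kk^+}(\psi)\ge c_1\,e\qquad\text{and}\qquad G_{\kk^-}(\psi)\le-c_1\,e .
\]
\end{proposition}

\begin{proof}
Denote by $r_0,E_0$ and $r_1,E_1$ the values of $r,E$ at $\psi$ and at $\varphi_k(\psi)$. By \eqref{eq:phiprime} and the mean value theorem, there is $\Lambda\in[1,C]$ such that
\begin{equation}\label{eq:gain}
\begin{aligned}
G_k(\psi)&=\Lambda\,\cos^2\theta_k\;\big(h(\psi)-h(\varphi_k(\psi))\big)\\
&=\frac{e\,\Lambda}4\,\cos^2\theta_k\;(r_0+r_1)\,(\cos E_0-\cos E_1).
\end{aligned}
\end{equation}
By \eqref{eq:theta}, we have $c\,k\le\tan\theta_k\le C\,k$. Therefore
\begin{equation}\label{eq:large}
|G_k|\le\frac{C\,e}{k^2}\qquad\text{and}\qquad\frac ck\le\pi-2\theta_k\le\frac Ck ,
\end{equation}
with constants independent of $k$.

\medskip

We first take $k=1$. Since $\varphi_1(\psi)-\psi\notin2\pi\Z$, the function $\cos E_0-\cos E_1$ is positive at $\psi=0$ and negative at $\psi=\pi$. It is continuous in $(\psi,e)\in\R\times[0,e_*]$. By \eqref{eq:gain}, there are $d>0$ and $c_1>0$ such that
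\begin{equation}\label{eq:short}
G_1\ge2c_1e\quad\text{on }[-d,d],\qquad G_1\le-2c_1e\quad\text{on }[\pi-d,\pi+d].
\end{equation}

Next we take $k$ large. By \eqref{eq:large}, the map $\varphi_k\circ\varphi_k$ moves every point of $\R/2\pi\Z$ backwards by an amount between $2c/k$ and $2C/k$. If $2C/k\le d$, then any point enters whichever of the two intervals in \eqref{eq:short} we choose, after at most $\pi k/c+1$ iterations of this map. By the chain rule and \eqref{eq:large}, these iterations contribute at most $C\,e/k$ to $G$ in absolute value.

We fix $k=K$ so large that this contribution is at most $c_1e$, and we append the letter $1$. This gives $\kk^\pm$ and the bound $L$ on their lengths. The upper bound for $|G_\kk|$ follows from \eqref{eq:large}.
\end{proof}

From now on we use only the arcs with $k\in\{1,K\}$.

\section{Local analysis of an encounter}

We treat \eqref{eq:R3} and \eqref{eq:Hill} together. For $\nu\in[0,1)$, consider the equation
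\begin{equation}\label{eq:nu}
\ddot q=-\frac q{|q|^3}-B_\nu(t,q),\qquad B_\nu(t,q):=(1-\nu^3)\int_0^1\mathcal A\big(R(t)+\lambda\,\nu\,q\big)\,q\;d\lambda .
\end{equation}
For $\nu=0$ this is \eqref{eq:Hill}. For $\nu=m^{1/3}$ it is \eqref{eq:R3} in the variable $q=x/\nu$, because $\mathcal A$ is the derivative of $x\mapsto x/|x|^3$.

To an encounter of speed $v$ we associate
\[
l:=\log v,\qquad\mu:=v^{-3}\qquad\text{and}\qquad\eps:=v^{-2}+\nu\,v .
\]
The small parameter of the construction is $\eps$. The function $y:=q/v$ satisfies
\begin{equation}\label{eq:y}
\ddot y=f(y)-A(t)\,y-g(t,l,y),\qquad f(y):=-\mu\,\frac y{|y|^3},
\end{equation}
where $g:=v^{-1}B_\nu(t,vy)-A(t)y$. For bounded $y$ and small $\eps$, we have
\begin{equation}\label{eq:g}
|g|+|\partial_tg|+|\partial_lg|\le C\,\nu v\,|y|\qquad\text{and}\qquad|\partial_yg|\le C\,\nu v .
\end{equation}

\medskip

We measure directions in the moving frame, setting
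\[
u(t,\omega):=\cos\omega\;\Tt(t)+\sin\omega\;\Nn(t),
\]
and we denote by $X_{t,\omega}$ the Jacobi field which vanishes at time $t$ with velocity $u(t,\omega)$. We define
\[
\Omega^+_\sigma:=\left[\tfrac\pi2+\gamma,\pi-\gamma\right]+\sigma\pi,\qquad\Omega^+:=\Omega^+_0\cup\Omega^+_1,\qquad\Omega^-:=\left[\gamma,\tfrac\pi2-\gamma\right]+\{0,\pi\}.
\]
By Proposition~\ref{pr:arc} (ii) and compactness, we can fix $\gamma>0$ so that the initial direction of every arc of type $(k,\sigma)$ lies in $\Omega^+_\sigma$ and its final direction lies in $\Omega^-$, both at distance at least $\gamma$ from the boundary.

\medskip

A \emph{state} is a point
\[
S=(t,l,\omega^-,\omega^+)\in\R\times\R\times\Omega^-\times\Omega^+ .
\]
The vectors $u^\pm:=u(t,\omega^\pm)$ span lines which make an angle at least $2\gamma$. We set
\[
\mathbf i:=\frac{u^--u^+}{|u^--u^+|},\qquad\mathbf j:=\frac{u^-+u^+}{|u^-+u^+|},\qquad p:=\frac2{|u^--u^+|}\in[1+c,C],
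\]
and we define $Q(\xi)$ by
\[
Q=(p-\cosh H)\,\mathbf i+\sqrt{p^2-1}\,\sinh H\;\mathbf j,\qquad\xi=p\sinh H-H .
\]
This is the solution of $Q''=-Q/|Q|^3$ which has its pericenter at $\xi=0$ and satisfies $Q'(\pm\infty)=u^\pm$.

We denote by $q_S$ the solution of \eqref{eq:nu} such that
\[
q_S(t)=v^{-2}Q(0)\qquad\text{and}\qquad\dot q_S(t)=v\,Q'(0).
\]
When $\eps$ is small, $q_S$ has an encounter of speed $v$ at time $t$. We write
\[
y(\tau):=v^{-1}q_S(t+\tau),\qquad y_0(\tau):=\mu\,Q(\tau/\mu),\qquad\rho:=\mu+|\tau| .
\]
Then $y_0''=f(y_0)$, and $y$ and $y_0$ have the same Cauchy data at $\tau=0$. Below, $\partial$ stands for the derivative with respect to any of the four components of $S$, with $\tau$ fixed.

We claim that, for $\tau\ge0$,
\begin{equation}\label{eq:kepler}
c\rho\le|y_0|\le C\rho,\qquad|\partial y_0|\le C\rho,\qquad|y_0'-u^+|+|\partial(y_0'-u^+)|\le\frac{C\mu}\rho .
\end{equation}
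Indeed, for $\xi\ge0$, both $|Q|=p\cosh H-1$ and $\exp H$ are comparable to $1+\xi$. The vector $Q'-u^+$ is a smooth function of $(p,\mathbf i,\mathbf j)$ and of $\exp(-H)\in[0,1]$, and it vanishes when $\exp(-H)=0$. Moreover, $\partial_pH$ is bounded for fixed $\xi$, and $\partial_ly_0'=3\,\xi\,Q''(\xi)$ with $\xi=\tau/\mu$. These facts give the first and third estimates. The second follows from the third by integration, since $|\partial y_0(0)|\le C\mu$.

\begin{lemma}\label{le:gronwall}
Let $\mu,\tau_1\in(0,1]$. Assume that $z(0)=z'(0)=0$ and that
\[
|z''|\le C\,(1+\mu\rho^{-3})\,|z|+C\rho\qquad\text{on }[0,\tau_1].
\]
Then $|z'|\le C'\rho^2$ and $|z|\le C'\rho^3$ on $[0,\tau_1]$, where $C'$ depends only on $C$.
\end{lemma}

\begin{proof}
Let $M(\tau):=\max_{[0,\tau]}|z'|$. Then $|z|\le\rho M$, and so
\[
M(\tau)\le C\rho(\tau)^2+C\int_0^\tau(\rho+\mu\rho^{-2})\,M .
\]
Since $\int_0^1(\rho+\mu\rho^{-2})\le3$, Gronwall's inequality gives the result.
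\end{proof}

The next statement says that, after an encounter, the solution is $\mathcal C^1$ close to a Jacobi field which does not depend on the incoming direction.

\begin{proposition}\label{pr:local}
There exists $\tau_0\in(0,1)$ such that, if $\eps$ is small enough, $y$ is defined on $[0,\tau_0]$ and satisfies there
\begin{equation}\label{eq:size}
c\rho\le|y|\le C\rho\qquad\text{and}\qquad\frac14\le\frac12|y'|^2-\frac\mu{|y|}\le1 .
\end{equation}
Moreover, $W(\tau):=y(\tau)-X_{t,\omega^+}(t+\tau)$ satisfies
\begin{equation}\label{eq:W}
|W|+|\partial W|\le C\eps\qquad\text{and}\qquad|W'|+|\partial W'|\le C\left(\eps+\frac\mu\rho\right).
\end{equation}
The same holds on $[-\tau_0,0]$, with $\omega^-$ in place of $\omega^+$.
\end{proposition}

\begin{proof}
We treat $\tau\ge0$; the other case is identical. Let $z:=y-y_0$. As long as $\tau\le1$ and $|z|\le|y_0|/2$, equations \eqref{eq:y}, \eqref{eq:g} and \eqref{eq:kepler} give
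\[
|z''|\le|f(y)-f(y_0)|+C|y|\le C\mu\rho^{-3}|z|+C\rho .
\]
By Lemma~\ref{le:gronwall}, $|z|\le C\rho^3$ and $|z'|\le C\rho^2$. If $\tau_0$ is small and $\mu\le\tau_0$, this implies $|z|\le|y_0|/4$ for $\tau\le\tau_0$. By continuity, the estimates hold on all of $[0,\tau_0]$, which proves the first part of \eqref{eq:size}.

The function $\frac12|y'|^2-\mu/|y|$ is equal to $1/2$ at $\tau=0$, and its derivative is $-(Ay+g)\cdot y'=\cO(\rho)$. After decreasing $\tau_0$, we get the second part of \eqref{eq:size}.

\medskip

We now differentiate with respect to the state. With $\chi:=\partial\log\mu\in\{0,-3\}$, we have
\[
(\partial z)''=Df(y)\,\partial z+\big(Df(y)-Df(y_0)\big)\,\partial y_0+\chi\,\big(f(y)-f(y_0)\big)-\partial(Ay+g),
\]
where the last term is a total derivative. The first term is $\cO(\mu\rho^{-3}|\partial z|)$. The second and third are $\cO(\mu)$, because $|z|\le C\rho^3$. The last one is $\cO(|\partial z|+\rho)$. Since $\partial z$ has zero Cauchy data, Lemma~\ref{le:gronwall} gives $|\partial z|\le C\rho^3$. Inserting the bounds for $z$ and $\partial z$ into their equations, we obtain
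\[
z''=-Ay+\cO(\mu+\nu v)\qquad\text{and}\qquad(\partial z)''=-\partial(Ay)+\cO(\mu+\nu v).
\]
We integrate once and subtract the corresponding identities for $X_{t,\omega^+}$. This gives
\begin{align*}
W'(\tau)&=(y_0'-u^+)-\int_0^\tau AW+\cO(\mu+\nu v),\\
\partial W'(\tau)&=\partial(y_0'-u^+)-\int_0^\tau\partial(AW)+\cO(\mu+\nu v).
\end{align*}
At $\tau=0$, both $W$ and $\partial W$ are $\cO(\mu)$. Also, $\int_0^1\mu/\rho\le C\mu|\log\mu|\le Cv^{-2}$. Therefore \eqref{eq:W} follows from \eqref{eq:kepler} and Gronwall's inequality.
\end{proof}

\begin{corollary}\label{co:far}
Assume that $|X_{t,\omega^+}|\ge c$ on an interval $[t+\tau_0,t']$ of length at most $C$. If $\eps$ is small enough, then $q_S$ is defined on this interval. At any time $t''$ in it, $v^{-1}(q_S,\dot q_S)$ and $(X_{t,\omega^+},\dot X_{t,\omega^+})$ differ by $\cO(\eps)$, and so do their first derivatives with respect to $S$ and $t''$. The analogous statement holds before time $t$, with $X_{t,\omega^-}$.
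\end{corollary}

\begin{proof}
At $\tau=\tau_0$, all the quantities in \eqref{eq:W} are $\cO(\eps)$. In the region $c/2\le|y|\le C$, equation \eqref{eq:y} differs from the Jacobi equation by terms which are $\cO(\eps)$, together with their first derivatives in $(t,l,y)$. We conclude by Gronwall's inequality, applied to the equation and to its linearization.
\end{proof}

\section{Connecting consecutive encounters}

Fix $k\in\{1,K\}$ and $\sigma\in\{0,1\}$. For the collision arc of type $(k,\sigma)$ starting at time $t$, let $\alpha(t)$ be its initial direction, $T(t)$ its final time, $\kappa(t)$ the logarithm of the ratio of its final and initial speeds, and $\beta(t)$ its final direction. We set
\[
U_0(t):=\big(\alpha(t),T(t),\kappa(t),\beta(t)\big).
\]
We now perturb this arc into a solution of \eqref{eq:nu} which joins two encounters. The incoming direction of the first encounter and the outgoing direction of the second remain free.

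\begin{proposition}\label{pr:connect}
There is $\eps_0>0$ such that, on the set of all
\[
(t,l,\omega^-,\tilde\omega^+)\in\R\times\R\times\Omega^-\times\Omega^+\qquad\text{with}\qquad\eps\le\eps_0,
\]
there is a $\mathcal C^1$ map $U=(\omega^+,\tilde t,\tilde l-l,\tilde\omega^-)$ with the following properties.
\begin{itemize}
\item[(i)] The difference $U-U_0(t)$ and its first derivatives are $\cO(\eps)$. In particular, $\omega^+\in\Omega^+_\sigma$ and $\tilde\omega^-\in\Omega^-$.
\item[(ii)] The states $S:=(t,l,\omega^-,\omega^+)$ and $\tilde S:=(\tilde t,\tilde l,\tilde\omega^-,\tilde\omega^+)$ define the same solution $q_S=q_{\tilde S}$ on $[t,\tilde t\,]$. On this interval,
\begin{equation}\label{eq:bounds}
c\,v^2\le\cE\le C\,v^2\qquad\text{and}\qquad c\,v^{-2}\le|q_S|\le C\,v .
\end{equation}
\end{itemize}
We then say that $S$ is \emph{connected} to $\tilde S$.
\end{proposition}

\begin{proof}
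Let $t_*:=(t+T(t))/2$. We regard $U$ as an unknown in a ball of small fixed radius about $U_0(t)$, and we have to solve
\[
\mathcal F:=v^{-1}\big(q_S-q_{\tilde S},\ \dot q_S-\dot q_{\tilde S}\big)(t_*)=0 .
\]
The collision arc has no interior zero. Hence, if the ball is small, $X_{t,\omega^+}$ is bounded away from $0$ on $[t+\tau_0,t_*]$, and $X_{\tilde t,\tilde\omega^-}$ is bounded away from $0$ on $[t_*,\tilde t-\tau_0]$. The values of $\eps$ for $S$ and $\tilde S$ are comparable. By Corollary~\ref{co:far}, $\mathcal F-\mathcal F_0$ and all its first derivatives are $\cO(\eps)$, where $\mathcal F_0(t,U)$ denotes the Cauchy data at $t_*$ of the Jacobi field
\[
X_{t,\omega^+}-\exp(\tilde l-l)\,X_{\tilde t,\tilde\omega^-}.
\]
By the definition of $U_0$, we have $\mathcal F_0(t,U_0(t))=0$.

\medskip

We claim that $D_U\mathcal F_0$ is invertible at this point. Writing $X:=X_{t,\omega^+}$ and $\tilde X:=X_{\tilde t,\tilde\omega^-}$, we must show that the four Jacobi fields
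\[
Z:=\partial_{\omega^+}X,\qquad\partial_{\tilde t}\tilde X,\qquad\tilde X,\qquad\partial_{\tilde\omega^-}\tilde X
\]
are linearly independent. The last two vanish at time $\tilde t$, with orthogonal unit velocities. It is therefore enough to check that the values of the first two at time $\tilde t$ are independent.

Differentiating $\tilde X(\tilde t)=0$, we see that $\partial_{\tilde t}\tilde X$ takes the value $-u(\tilde t,\tilde\omega^-)$, which is parallel to $\dot X(\tilde t)$. The field $Z$ vanishes at time $t$ and is not a multiple of $X$, so $Z(\tilde t)\neq0$ by Proposition~\ref{pr:arc} (i). Finally, $\dot X\cdot Z-X\cdot\dot Z$ vanishes at time $t$, hence also at time $\tilde t$. Thus $Z(\tilde t)$ is orthogonal to $\dot X(\tilde t)$, and the claim follows.

\medskip

By periodicity and compactness, the inverse $M(t)$ of $D_U\mathcal F_0(t,U_0(t))$ is uniformly bounded. If the radius of the ball and $\eps_0$ are small enough, $U\mapsto U-M(t)\,\mathcal F$ is a contraction of the ball. Its fixed point is a $\mathcal C^1$ function of the data and satisfies $|U-U_0(t)|\le C\eps$. Differentiating the identities $\mathcal F=0$ and $\mathcal F_0(t,U_0(t))=0$ and comparing the results, we obtain the estimate for the derivatives.

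The bounds \eqref{eq:bounds} follow from \eqref{eq:size} within distance $\tau_0$ of $t$ and $\tilde t$, and from Corollary~\ref{co:far} on the rest of the interval.
\end{proof}

In the next section, the type of each arc will be chosen according to the time and speed of the current encounter. We therefore need to know that later choices have almost no effect on these two quantities. For this purpose we work with curves of states.

\begin{definition}
A \emph{curve of states} is a $\mathcal C^1$ map $\Gamma=(t,l,\omega^-):\Omega^+\to\R\times\R\times\Omega^-$. Its states are the points $(\Gamma(\omega),\omega)$ with $\omega\in\Omega^+$, and its \emph{width} is
\[
\|\Gamma\|:=\sup|\Gamma'|+\operatorname{diam}\Gamma(\Omega^+).
\]
We denote by $\eps(\Gamma)$ the largest value of $\eps$ among its states.
\end{definition}

\begin{lemma}\label{le:curve}
There is $\delta>0$ with the following property. Assume that $\|\Gamma\|\le\delta$ and $\eps(\Gamma)\le\eps_0$, and let a type $(k,\sigma)$ be given. Then there exist a curve of states $\tilde\Gamma$ with $\|\tilde\Gamma\|\le C\,\eps(\Gamma)$ and a continuous map $\Pi:\Omega^+\to\Omega^+_\sigma$ such that, for every $\tilde\omega\in\Omega^+$, the state of $\Gamma$ at $\Pi(\tilde\omega)$ is connected to the state of $\tilde\Gamma$ at $\tilde\omega$.
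\end{lemma}

\begin{proof}
Write $\eps$ for $\eps(\Gamma)$, and let $U^1$ be the first component of $U$. For fixed $\tilde\omega\in\Omega^+$, the map
\[
\omega\mapsto U^1(\Gamma(\omega),\tilde\omega)
\]
sends the interval $\Omega^+_\sigma$ into itself. Its derivative is bounded by $C\delta$, which is at most $1/2$ if $\delta$ is small. Let $\Pi(\tilde\omega)$ be its fixed point, which is a $\mathcal C^1$ function of $\tilde\omega$.

Since $U_0$ does not depend on $\tilde\omega$, Proposition~\ref{pr:connect} (i) shows that the derivative of $U$ in $\tilde\omega$ is $\cO(\eps)$, and so is its oscillation as $\tilde\omega$ ranges over $\Omega^+$. Hence the derivative and the oscillation of $\Pi$ are $\cO(\eps)$. The same is true of $\Gamma\circ\Pi$, because $\Pi$ takes its values in a single interval.

We define $\tilde\Gamma(\tilde\omega):=(\tilde t,\tilde l,\tilde\omega^-)$ by applying Proposition~\ref{pr:connect} to the data $(\Gamma(\Pi(\tilde\omega)),\tilde\omega)$. The preceding bounds give $\|\tilde\Gamma\|\le C\eps$.
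\end{proof}

\section{Solutions with prescribed energy}

The following result contains the main step of the proofs of all three theorems.

\begin{proposition}\label{pr:forward}
If $C_0$ is large enough, the following holds. Let $0<e\le e_*$ and $\nu\in[0,1)$, and let $F$ be a $\mathcal C^1$ function such that
\[
F\ge\frac{C_0}e,\qquad\nu^2F\le\frac{e^2}{C_0}\qquad\text{and}\qquad|F'|\le\frac e{C_0}\,F .
\]
Then, for every $t_0\in\R$ and every sequence $(\sigma_n)_{n\ge0}$ in $\{0,1\}$, equation \eqref{eq:nu} has a solution on $[t_0,+\infty)$ which satisfies \eqref{eq:concl2} and has encounters satisfying \eqref{eq:concl1} for all $n\ge0$. The outgoing direction of its $n$-th encounter belongs to $\Omega^+_{\sigma_n}$.
\end{proposition}

\begin{proof}
The \emph{action} of a state is $I:=\frac12\,r\bar r\,v^2$, where $r$ and $\bar r$ are evaluated at the time of the state. We shall construct curves of states $\Gamma_n$. We denote by $\hat t_n$, $\hat\psi_n$ and $\hat I_n$ the time, the angle $\psi$ and the action of the state of $\Gamma_n$ at $\omega=3\pi/4$, and we set
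\[
D_n:=\log\hat I_n-\log F(\hat t_n).
\]
The curve $\Gamma_0$ is constant, equal to $(t_0,l_0,\pi/4)$, where $l_0$ is chosen so that $D_0=0$. Once $k_n\in\{1,K\}$ has been chosen, $\Gamma_{n+1}$ and $\Pi_n$ are obtained by applying Lemma~\ref{le:curve} to $\Gamma_n$ with the type $(k_n,\sigma_n)$.

At each step $l$ changes by at most $C$. Hence, as long as $\eps_n:=\eps(\Gamma_n)$ stays small, we have $\|\Gamma_n\|\le C\eps_n\le\delta$, and the construction can be continued. By Proposition~\ref{pr:arc} (iii) and Proposition~\ref{pr:connect} (i),
\begin{equation}\label{eq:step}
\hat\psi_{n+1}=\varphi_{k_n}(\hat\psi_n)+\cO(\eps_n),\qquad\log\hat I_{n+1}=\log\hat I_n+G_{k_n}(\hat\psi_n)+\cO(\eps_n).
\end{equation}

\medskip

We choose the $k_n$ in blocks. For each $\psi$, fix once and for all two words $\kk^\pm(\psi)$ as in Proposition~\ref{pr:words}. Suppose that a block starts at the index $n$, and that
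\begin{equation}\label{eq:induct}
|D_n|\le2C_1e .
\end{equation}
We take $(k_n,\dots,k_{n+j-1})$ to be the word $\kk:=\kk^+(\hat\psi_n)$ if $D_n\le0$, and the word $\kk:=\kk^-(\hat\psi_n)$ otherwise.

The block has at most $L$ steps. By \eqref{eq:induct}, $v^2$ is comparable to $F(\hat t_n)$ throughout the block, and therefore
\[
\eps\le C\left(\frac1F+\nu\sqrt F\right)\le\frac{C\,e}{\sqrt{C_0}} .
\]
So all the steps of the block can be carried out if $C_0$ is large. The block lasts a time at most $C$, during which $\log F$ varies by at most $Ce/C_0$. Iterating \eqref{eq:step}, we find
\[
D_{n+j}=D_n+G_\kk(\hat\psi_n)+\cO\left(\frac e{\sqrt{C_0}}\right).
\]
We choose $C_0$ so large that the error term is at most $c_1e$ in absolute value. If $D_n\le0$, then $0\le D_{n+j}-D_n\le2C_1e$. If $D_n>0$, then $-2C_1e\le D_{n+j}-D_n\le0$. In both cases \eqref{eq:induct} holds at the index $n+j$, where the next block starts.

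By induction, $\Gamma_n$ is defined for all $n\ge0$. Using \eqref{eq:step} inside the blocks, we get $|D_n|\le Ce$ and $\|\Gamma_n\|\le Ce/\sqrt{C_0}$ for all $n$.

\medskip

Since $\Omega^+$ is compact and the maps $\Pi_n$ are continuous, there is a sequence $(\omega_n)_{n\ge0}$ in $\Omega^+$ such that $\omega_n=\Pi_n(\omega_{n+1})$ for all $n$. Each state $S_n:=(\Gamma_n(\omega_n),\omega_n)$ is connected to $S_{n+1}$, so all these states lie on a single solution.

Let $t_n$ and $v_n$ be the time and speed of $S_n$. We have $2\pi-C\eps_n\le t_{n+1}-t_n\le C$ and $|q(t_n)|\le Cv_n^{-2}$. Since $r\bar r=1-e^2\cos^2E$, the bounds on $D_n$ and $\|\Gamma_n\|$ give
\[
\left|\log\frac{v_n^2}{2F(t_n)}\right|\le Ce .
\]
This proves \eqref{eq:concl1}, and \eqref{eq:concl2} follows from \eqref{eq:bounds}. Finally, $\nu|q|\le Ce/\sqrt{C_0}\le(1-e_*)/2$ when $C_0$ is large, so the solution also stays away from the sun.
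\end{proof}

\begin{proof}[Proof of Theorems~\ref{th:main} and \ref{th:restricted}]
We apply Proposition~\ref{pr:forward} with initial times tending to $-\infty$. By \eqref{eq:concl2}, on each compact interval of time, the solutions stay in a compact subset of the phase space which contains no singularity. We index their encounters so that the one with index $0$ is the first to occur at a nonnegative time. Along a subsequence, the solutions and the times of their encounters converge. The limit is a solution of \eqref{eq:nu} on $\R$ which satisfies \eqref{eq:concl1} and \eqref{eq:concl2}.

Taking $\nu=m^{1/3}$ and replacing $F$ by $F/\nu^2$, we obtain Theorem~\ref{th:restricted}.

Taking $\nu=0$, we obtain Theorem~\ref{th:main}, except for the estimate of $\cJ$. Along any solution of \eqref{eq:Hill},
\[
\dot\cJ=\frac12\,q\cdot\dot Aq+q\wedge Aq .
\]
When $e=0$, the two terms are $-3(q\cdot R)(q\cdot\dot R)$ and $3(q\cdot R)(q\cdot\dot R)$. The right-hand side is thus a quadratic form in $q$ which depends smoothly on $e$ and vanishes at $e=0$. Hence
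\begin{equation}\label{eq:Jdot}
|\dot\cJ|\le C\,e\,|q|^2 .
\end{equation}
At time $t_n$ we have $|q|\le Cv_n^{-2}$ and $|\dot q|\le Cv_n$, so
\[
\cJ(t_n)=\frac{v_n^2}2+\cO(v_n^{-1})=\big(1+\cO(e)\big)\,F(t_n).
\]
Integrating \eqref{eq:Jdot} between consecutive encounters, we conclude that $|\cJ-F|\le CeF$ at all times.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:entropy}]
Let $\Lambda^+$ be the set of Cauchy data at time $0$ whose solution exists and satisfies \eqref{eq:concl2} for all $t\ge0$. This set is compact, and the time $2\pi$ map $\mathcal P$ sends it into itself. Proposition~\ref{pr:forward}, with $\nu=0$ and $t_0=0$, associates a point of $\Lambda^+$ to each sequence $(\sigma_n)$.

Consider two sequences which first differ at the index $n$. They lead to the same curve $\Gamma_n$ and to the same $k_n$. The $n$-th encounters of the two solutions therefore have the same $t$ and $l$, and opposite outgoing directions, up to errors $\cO(\eps_n)$. By Proposition~\ref{pr:local}, the two solutions are at distance at least $c\sqrt F$ from each other at the time $\hat t_n+\tau_0/2$, which is at most $C(n+1)$.

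By uniform continuity of the flow on $[0,2\pi]\times\Lambda^+$, there is $d>0$ such that, for every $n\ge1$, the set $\Lambda^+$ contains $2^n$ points which are pairwise $d$-separated by the first $Cn$ iterates of $\mathcal P$. Hence the entropy of $\mathcal P$ on $\Lambda^+$ is at least $(\log2)/C$. Every invariant measure on $\Lambda^+$ is carried by the compact invariant set $\bigcap_{j\ge0}\mathcal P^j(\Lambda^+)$. By the variational principle, $\mathcal P$ has the same entropy on this set.
\end{proof}

\begin{remark}\label{re:sharp}
The restriction on the growth of $F$ cannot be removed. Along any solution of \eqref{eq:Hill}, we have $\dot\cE=(2q-Aq)\cdot\dot q$ and
\[
|q|^2|\dot q|^2=2\,\cE|q|^2+2|q|-2|q|^4\le\cE^2+2 .
\]
Hence $|\dot\cE|\le C(1+|\cE|)$, and no solution grows faster than exponentially.

The factor $e$ is also necessary. Let $\lambda>0$. Suppose that $\cE\le M\exp(\lambda t)$ for $t\ge0$, and that there are encounters at times $t_n\to+\infty$ with $v_n^2\ge c\,M\exp(\lambda t_n)$, as in Corollary~\ref{co:final} (i). Since $\cJ(t_n)=v_n^2/2+\cO(1+v_n)$ and $|q|^2\le1+M\exp(\lambda t)$, integration of \eqref{eq:Jdot} gives $\lambda\le Ce$.
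\end{remark}

\begin{thebibliography}{99}

\bibitem{Arn} V. I. Arnold, \emph{Instability of dynamical systems with several degrees of freedom}, Soviet Math. Dokl. 5 (1964), 581--585.

\bibitem{Bol1} S. Bolotin, \emph{Shadowing chains of collision orbits}, Discrete Contin. Dyn. Syst. 14 (2006), 235--260.

\bibitem{Bol2} S. Bolotin, \emph{Symbolic dynamics of almost collision orbits and skew products of symplectic maps}, Nonlinearity 19 (2006), 2041--2063.

\bibitem{BM} S. Bolotin and R. S. MacKay, \emph{Periodic and chaotic trajectories of the second species for the $n$-centre problem}, Celestial Mech. Dynam. Astronom. 77 (2000), 49--75.

\bibitem{BGS} J. Burgos, M. Gidea and C. Sierpe, \emph{Arnold diffusion in the elliptic Hill 4-body problem: geometric method and numerical verification}, preprint.

\bibitem{CG} M. J. Capi\'nski and M. Gidea, \emph{Arnold diffusion, quantitative estimates, and stochastic behavior in the three-body problem}, Comm. Pure Appl. Math. 76 (2023); arXiv:1812.03665.

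\bibitem{CGL} M. J. Capi\'nski, M. Gidea and R. de la Llave, \emph{Arnold diffusion in the planar elliptic restricted three-body problem: mechanism and numerical verification}, Nonlinearity 30 (2017); arXiv:1510.00591.

\bibitem{DKRS} A. Delshams, V. Kaloshin, A. de la Rosa and T. M. Seara, \emph{Global instability in the restricted planar elliptic three body problem}, Comm. Math. Phys. 366 (2019), 1173--1228.

\bibitem{FGKR} J. F\'ejoz, M. Guardia, V. Kaloshin and P. Rold\'an, \emph{Kirkwood gaps and diffusion along mean motion resonances in the restricted planar three-body problem}, J. Eur. Math. Soc. 18 (2016), 2315--2403.

\bibitem{GT} V. Gelfreich and D. Turaev, \emph{Unbounded energy growth in Hamiltonian systems with a slowly varying parameter}, Comm. Math. Phys. 283 (2008), 769--794.

\bibitem{GKMR} M. Guardia, V. Kaloshin, P. Mart\'in and P. Rold\'an, \emph{Stochastic behavior along mean motion resonances in the restricted planar 3-body problem}, arXiv:2603.19894.

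\bibitem{GPS} M. Guardia, J. Paradela and T. M. Seara, \emph{A degenerate Arnold diffusion mechanism in the restricted 3-body problem}, arXiv:2302.06973.

\bibitem{Hen} M. H\'enon, \emph{Numerical exploration of the restricted problem. V. Hill's case: periodic orbits and their stability}, Astron. Astrophys. 1 (1969), 223--238.

\bibitem{Horse} \emph{Hyperbolic horseshoes in the planar elliptic restricted three-body problem for all positive primary masses and eccentricities $0<e<1$}, preprint, arXiv:2612.23487.

\bibitem{Ich} S. Ichtiaroglou, \emph{Elliptic Hill's problem: the continuation of periodic orbits}, Astron. Astrophys. 92 (1980), 139--141.

\bibitem{Moe} R. Moeckel, \emph{Generic drift on Cantor sets of annuli}, in Celestial Mechanics, Contemp. Math. 292 (2002), 163--171.

\bibitem{Poi} H. Poincar\'e, \emph{Les m\'ethodes nouvelles de la m\'ecanique c\'eleste}, Vol. III, Chapter XXXII, Gauthier-Villars, Paris, 1899.

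\bibitem{Ste} R. G. Stern, \emph{Singularities in the analytic solution of the linearized variational equations of elliptical motion}, MIT Experimental Astronomy Laboratory report, 1964.

\end{thebibliography}

\end{document}
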